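\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\sect}[2]{\medskip\noindent{\bf #1. #2}\par\nopagebreak\smallskip}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{{\bf GL}}
\newcommand{\g}{\mathfrak g}

\begin{document}

\title[Products of conjugacy classes]{Products of conjugacy classes, tensor products,\\ and orbits in multiple flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the tuples of conjugacy classes $C_1,\ldots,C_d$ of $\GL_n(\mathbb C)$ for which $1\in C_1\cdots C_d$, and we solve the same problem for sums of matrices. The eigenvalues are arbitrary, irreducibility is not required, and the classes are not replaced by their closures. For large $q$, the same criterion decides whether a tensor product of irreducible principal series characters of $\GL_n(\mathbb F_q)$ contains the trivial character. We deduce the conjecture of Letellier and Nam on tensor squares of unipotent characters.
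\end{abstract}

\maketitle

Given the Jordan forms of several matrices, which Jordan forms can their product, or their sum, have? Two variants of this classical question have been answered. One is the Deligne--Simpson problem, where the matrices must have no common invariant subspace. In the other, every conjugacy class is replaced by its closure. Here we answer the question itself.

Popov \cite{P} related invariants in tensor products to orbits in multiple flag varieties and, in type ${\sf A}$, to the real and imaginary roots of a star-shaped quiver. Over a finite field a similar relation gives an exact count, in which a real root contributes once and an imaginary root contributes many times. We prove that the same expression governs products of conjugacy classes. Sections 1--3 contain definitions, examples and notation. The results are stated in Section 4 and proved in Sections 5--10. The ground field is $\mathbb C$ unless another is named.

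\sect{1}{Basic definition}

Fix positive integers $n,d$ and nonempty finite sets $\Xi_1,\ldots,\Xi_d$. They lie in $\mathbb C^\times$ in the \emph{multiplicative case} and in $\mathbb C$ in the \emph{additive case}. A \emph{solution} is a space $V$ of dimension at most $n$ with operators $A_1,\ldots,A_d$, the eigenvalues of $A_i$ lying in $\Xi_i$, such that
\begin{equation}\label{eq}
A_1\cdots A_d=1,\qquad\text{respectively}\qquad A_1+\cdots+A_d=0 .
\end{equation}

A \emph{type} of \emph{size} $m\leqslant n$ is a family of partitions $\lambda=(\lambda^{i,\xi})_{1\leqslant i\leqslant d,\ \xi\in\Xi_i}$ with $\sum_\xi|\lambda^{i,\xi}|=m$ for every $i$. The type of a solution is given by
$$\lambda^{i,\xi}_j=\dim\ker(A_i-\xi)^j-\dim\ker(A_i-\xi)^{j-1}.$$
Thus a type is a $d$-tuple of conjugacy classes, and the columns of its partitions are the Jordan blocks. We call $\lambda$ \emph{solvable} if it is the type of a solution. We call it \emph{balanced} if $\prod\xi^{|\lambda^{i,\xi}|}=1$, respectively $\sum|\lambda^{i,\xi}|\,\xi=0$.

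Let ${\rm Fl}(\lambda)$ be the product of $d$ varieties of flags in $\mathbb C^m$, where the successive quotients of the $i$th flag have the dimensions $\lambda^{i,\xi}_j$. Put
$$p(\lambda):=\dim{\rm Fl}(\lambda)-\dim{\bf PGL}_m .$$

\begin{definition}\label{root}
A type $\lambda$ of positive size is a \emph{root} if some point of ${\rm Fl}(\lambda)$ is an indecomposable system of flags. The root is \emph{real} if $p(\lambda)=0$ and \emph{imaginary} if $p(\lambda)>0$.
\end{definition}

Let $L$ be the product of copies of $\GL_n$ indexed by the pairs $(i,\xi)$, and let $E_\lambda$ be the simple polynomial $L$-module of highest weight $\lambda$. Define two finite dimensional $L$-modules by
$$R:=\bigoplus_{\alpha\text{ balanced real root}}E_\alpha,\qquad
I:=\bigoplus_{\gamma\text{ balanced imaginary root}}E_\gamma .$$

\sect{2}{Examples}

\begin{example}\label{e1}
Let $d=2$. All roots have size $1$. In the multiplicative case the balanced ones correspond to pairs of eigenvalues $(\xi,\xi^{-1})$. By the Cauchy formula, $E_\lambda$ occurs in $\Sym(R)$ exactly when $\lambda^{1,\xi}=\lambda^{2,\xi^{-1}}$ for all $\xi$, that is, when $\lambda$ is solvable.
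\end{example}

\begin{example}\label{e2}
Let $d=3$ and $\Xi_i=\{1\}$ in the multiplicative case. Every type is balanced. The types $((1),(1),(1))$ and $((1^2),(1^2),(1^2))$ are real roots, and $((1^3),(1^3),(1^3))$ is an imaginary root. The type $((1^2),(2),(2))$ is not solvable, although \eqref{eq} can be solved in the closures of its classes.
\end{example}

\begin{example}\label{e3}
In the additive case with $d=3$, consider the classes with $A_1^2=A_2^2=0$. Such roots have size at most $2$. In a balanced one, a nonzero eigenvalue $\xi$ of $A_3$ is accompanied by $-\xi$. The Cauchy formula then gives $\lambda^{3,\xi}=\lambda^{3,-\xi}$ for all such $E_\lambda$ in $\Sym(R)$. This is the known condition for a matrix to be a sum of two matrices of square zero \cite{WW}.
\end{example}

\sect{3}{Notation and conventions}

$\bullet$ List $\Xi_i$ as $\xi_{i1},\ldots,\xi_{iw_i}$, where $w_i=n|\Xi_i|$ and each element is repeated $n$ times in succession. Let $Q$ be the star with centre $0$ and legs $[i,1],\ldots,[i,w_i-1]$. Let $J$ be the set of vertices $[i,j]$ with $\xi_{ij}=\xi_{i,j+1}$. The coordinate vectors are denoted by $\varepsilon_v$.

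$\bullet$ For an integer vector $\alpha$ on $Q$ put $a_{ij}=\alpha_{[i,j-1]}-\alpha_{[i,j]}$, where $\alpha_{[i,0]}=\alpha_0$ and $\alpha_{[i,w_i]}=0$. The \emph{size} of $\alpha$ is $\alpha_0$, and $\alpha$ is \emph{balanced} if $\prod\xi_{ij}^{a_{ij}}=1$, respectively $\sum a_{ij}\xi_{ij}=0$. We identify a type with the vector whose $a_{ij}$ are its parts. The Cartan form satisfies
$$(\alpha,\alpha)=\sum a_{ij}^2-(d-2)\alpha_0^2 ,$$
and we put $p(\alpha)=1-(\alpha,\alpha)/2$, in agreement with Section 1. A type $\lambda$ has $(\lambda,\varepsilon_j)\leqslant0$ for $j\in J$.

$\bullet$ Let $\g$ be the Kac--Moody algebra of $Q$. By Kac's theorem \cite{K1}, a type is a root in the sense of Definition \ref{root} if and only if it is a root of $\g$. This can be decided by finitely many reflections. Roots of positive size have all $a_{ij}\geqslant0$. Hence the sum $\g_m$ of the root spaces of size $m>0$ is a finite dimensional polynomial $L$-module: the Chevalley generators indexed by $J$ act by brackets, and $\g_\alpha$ has weight $(a_{ij})$.

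$\bullet$ Real roots have norm $(\alpha,\alpha)=2$, and imaginary roots have norm $\leqslant0$. The positive imaginary roots are the Weyl translates of the nonzero vectors $\alpha\geqslant0$ with connected support and $(\alpha,\varepsilon_v)\leqslant0$ for all $v$ \cite[Ch.\,5]{K2}. In particular, $(\gamma,\gamma')\leqslant0$ for positive imaginary roots $\gamma,\gamma'$.

$\bullet$ $\Sigma$ is the set of balanced positive roots $\alpha$ such that $p(\alpha)>\sum p(\alpha_t)$ for every decomposition $\alpha=\sum\alpha_t$ into two or more balanced positive roots. By successive refinement, every balanced positive root $\alpha$ can be written as
\begin{equation}\label{dec}
\alpha=\sum\alpha_t,\qquad \alpha_t\in\Sigma,\qquad \sum p(\alpha_t)\geqslant p(\alpha).
\end{equation}

$\bullet$ $\Sym$ and ${\rm T}$ denote the symmetric and tensor algebras.

\sect{4}{Main results}

\begin{theorem}\label{t1}
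In both the multiplicative and the additive case, a type $\lambda$ is solvable if and only if $E_\lambda$ occurs in
$$\Sym(R)\otimes{\rm T}(I).$$
\end{theorem}

Only the terms of the same size as $\lambda$ matter, so this is a finite computation with Schur functions. The answer depends on the eigenvalues only through the set of balanced roots. Example \ref{e2} gives the following.

\medskip\noindent{\bf Corollary.} {\it Unipotent matrices with prescribed Jordan blocks and product $1$ exist if and only if nilpotent matrices with the same blocks and sum $0$ exist. For $d=3$, they exist whenever the Kronecker coefficient of the three partitions forming the type is nonzero.}\medskip

Embed the character group of $\mathbb F_q^\times$ in $\mathbb C^\times$. Let $U_\mu$ be the unipotent characters, labelled so that $U_{(m)}$ is trivial. Suppose that the eigenvalues of a class $C\subset\GL_n(\mathbb C)$ are $(q-1)$th roots of unity, and let $\lambda^\xi$ be its partitions. Let $\chi_C$ be the character of $\GL_n(\mathbb F_q)$ parabolically induced from $\bigotimes_\xi(\xi\circ\det)\,U_{\lambda^\xi}$. The $\chi_C$ are exactly the irreducible constituents of the principal series.

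\begin{theorem}\label{t2}
There is a number $q_0(n,d)$ such that, for $q\geqslant q_0(n,d)$ and all such classes,
$$\langle\chi_{C_1}\cdots\chi_{C_d},1\rangle\neq0\quad\Longleftrightarrow\quad 1\in C_1\cdots C_d .$$
For unipotent classes this holds for every $q$.
\end{theorem}

\begin{theorem}\label{t3}
Let $\mu$ be a partition of $n$, and let $C$ be the unipotent class whose Jordan blocks are the columns of $\mu$. The following properties are equivalent:
\begin{enumerate}
\item[\rm(i)] $\mu_1\leqslant\lceil n/2\rceil$;
\item[\rm(ii)] $C\cdot C$ contains every unipotent matrix;
\item[\rm(iii)] $U_\mu\otimes U_\mu$ contains every unipotent character.
\end{enumerate}
\end{theorem}

The equivalence of (i) and (iii) was conjectured by Letellier and Nam \cite{LN}. For the existence of such tensor squares for symmetric groups, see \cite{O}.

The closest predecessors of Theorem \ref{t1} are the results of Crawley-Boevey \cite{CB1}, \cite{CB3}: equation \eqref{eq} can be solved in the closures of the classes if and only if $\lambda$ is a sum of balanced positive roots. Irreducible solutions were studied by Simpson, Katz and Kostov (see \cite{Ko}), and their existence is decided in \cite{CB2}, \cite{CBS}, \cite{CBHu}. For generic eigenvalues all solutions are irreducible, so these papers cover that case. To our knowledge, no criterion for arbitrary classes was known.

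On the side of characters, the plethystic form of the answer goes back to Letellier. He treated generic tuples in \cite{L1} and gave a nonvanishing criterion for unipotent tuples in \cite{L2}; see \cite{Sc} for split semisimple characters. What is new in Theorem \ref{t2} is the equivalence with \eqref{eq} for nongeneric classes. Our separation of rigid and nonrigid modules is suggested by the generalized Kac--Moody algebras of \cite{SV} and \cite{DHS}, although their results are not used.

\sect{5}{Solutions as modules}

Let $\Lambda$ be the multiplicative, respectively the deformed, preprojective algebra of $Q$ attached to the $\xi_{ij}$ in \cite[\S8]{CBS}, respectively \cite{CB2}. Modules are finite dimensional, and their dimension vectors are balanced. If $\varepsilon_v$ is balanced, there is a simple module $S_v$ of that dimension. A simple module $S$ is \emph{rigid} if $\Ext^1(S,S)=0$. A module is \emph{strict} if the arrows pointing towards the centre act injectively and the opposite arrows act surjectively.

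We use five known facts. For (M1)--(M4) see \cite[\S\S1, 8]{CBS} in the multiplicative case, and \cite{CBHo}, \cite{CB1}, \cite{CB2}, \cite{CBK} in the additive case.

\begin{enumerate}
\item[(M1)] The exact functor $X\mapsto X_0$ takes modules of size $\leqslant n$ to solutions. It restricts to an equivalence on strict modules, and the dimension vector of a strict module is the type of its solution.

\item[(M2)] $\dim\Ext^1(X,Y)=\dim\Hom(X,Y)+\dim\Hom(Y,X)-(\dim X,\dim Y)$.

\item[(M3)] If $\varepsilon_v$ is not balanced, there is an equivalence with the modules over the algebra with reflected parameters, and it acts on dimension vectors as the reflection $s_v$. This fact and (M2) hold for arbitrary parameters.

\item[(M4)] Taking dimension vectors is a bijection from the rigid simple modules to the real roots in $\Sigma$. Every imaginary root in $\Sigma$ is the dimension vector of infinitely many simple modules.
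\end{enumerate}

Enlarge $Q$ by new vertices to a connected quiver containing a cycle. The $\Lambda$-modules become the modules that vanish at the new vertices. The larger algebra is $2$-Calabi--Yau \cite{KaSc}, \cite{CBK}, and we compute $\Ext^2$ over it. The last fact is the local structure theorem for such algebras; see \cite[\S6]{BGV}, \cite[\S5]{KaSc}, and the formality theorem of \cite{D}.

\begin{enumerate}
\item[(M5)] $\Ext^2(X,Y)\simeq\Hom(Y,X)^*$. The extension closure of finitely many distinct rigid simple modules $S_k$ is equivalent to the category of nilpotent modules over the ordinary preprojective algebra of the graph with $\dim\Ext^1(S_k,S_l)$ edges between $k$ and $l$.
\end{enumerate}

\begin{lemma}\label{strict}
A module is strict if and only if it has no submodule and no quotient $S_j$ with $j\in J$. Every module $X$ has a strict subquotient with the same space and operators at the centre. If $X$ has no submodule $S_j$, this subquotient can be taken to be a submodule.
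\end{lemma}

\begin{proof}
The condition is clearly necessary. Suppose that an arrow pointing towards the centre kills a vector $x\neq0$. The relations along the leg show that $x$ and its successive images under the outward arrows span a submodule. It vanishes at the centre. The form is positive definite on the legs, so a simple submodule of it is rigid by (M2). A balanced root on a leg is a sum of $\varepsilon_j$ with $j\in J$, so by (M4) this simple module is some $S_j$. Surjectivity is treated dually. The other assertions follow by removing submodules and quotients $S_j$ one at a time.
\end{proof}

\begin{lemma}\label{glue}
Let $V,V'$ be solutions of types $\mu,\nu$ and of total dimension at most $n$.
\begin{enumerate}
\item[\rm(i)] If a solution of type $\lambda$ is an extension of $V'$ by $V$, then $E_\lambda$ occurs in $E_\mu\otimes E_\nu$.
\item[\rm(ii)] If there is no nonzero morphism of solutions $V\to V'$, then every type occurring in $E_\mu\otimes E_\nu$ is solvable.
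\end{enumerate}
\end{lemma}

\begin{proof}
By the theorem of Green and Klein \cite[Ch.\,II]{M}, a nilpotent operator with prescribed Jordan types on a space, an invariant subspace and the quotient exists if and only if the corresponding Littlewood--Richardson coefficient is nonzero. These coefficients are unchanged by transposing the three partitions. This proves (i).

For (ii), the same theorem gives linear maps $B_i\colon V'\to V$ such that the matrices $\bigl(\begin{smallmatrix}A_i&B_i\\0&A'_i\end{smallmatrix}\bigr)$ lie in the required classes. Adding $A_iY_i-Y_iA_i'$ to $B_i$ preserves the class. It changes the upper right block of the product by
$$\Phi(Y)=\sum_iA_1\cdots A_{i-1}(A_iY_i-Y_iA'_i)A'_{i+1}\cdots A'_d .$$
It is enough to show that $\Phi$ is surjective.

Let a linear map $Z\colon V\to V'$ be orthogonal to the image of $\Phi$ under the trace pairing. Then $Z_i=A'_{i+1}\cdots A'_dZA_1\cdots A_{i-1}$ intertwines $A_i$ and $A_i'$. If $Z$ intertwines $A_l$ and $A'_l$ for all $l<i$, then $Z_i=(A'_i)^{-1}Z$ by \eqref{eq}. By induction $Z$ is a morphism of solutions, so $Z=0$. In the additive case $\Phi(Y)=\sum(A_iY_i-Y_iA_i')$, and the same conclusion is immediate.
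\end{proof}

\sect{6}{Rigid modules and real roots}

Let $S_k$, $k\in K$, be the rigid simple modules of size at most $n$, and put $\beta_k=\dim S_k$. The set $K$ is finite, and its elements of size zero form $J$. By (M2) and (M4),
\begin{equation}\label{neg}
(\alpha,\beta_k)\leqslant0\qquad\text{for }\alpha\in\Sigma,\ \alpha\neq\beta_k .
\end{equation}
Hence the numbers $(\beta_k,\beta_l)$ form a generalized Cartan matrix, and we regard $K$ as its graph. Let $\g_K$ be its derived Kac--Moody algebra, with generators $e_k,f_k$ and positive part $\mathfrak n_K$. We grade it by $\deg e_k=\beta_k$ and $\deg f_k=-\beta_k$.

\begin{lemma}\label{emb}
There is a graded homomorphism $\g_K\to\g$ that is injective on $\mathfrak n_K$. The image of $\mathfrak n_K$ contains $\g_\alpha$ for every balanced positive real root $\alpha$ of size at most $n$.
\end{lemma}

\begin{proof}
Send $e_k,f_k$ to normalized root vectors for $\pm\beta_k$, taking the Chevalley generators if $k\in J$. For $k\neq l$, the vectors $\beta_k-\beta_l$ and $\beta_l+(1-(\beta_k,\beta_l))\beta_k$ have norm at least $4$, so they are not roots. Thus the Chevalley--Serre relations hold.

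Suppose that $x\in\mathfrak n_K$ is a nonzero homogeneous element of the kernel whose degree has minimal height. Its degree is not any $\beta_k$: by \eqref{neg} that component is spanned by $e_k$. Hence $[f_k,x]=0$ for all $k$ by minimality. This contradicts \cite[Lemma 1.5]{K2}.

We show by induction on height that $\alpha$ is the degree of a positive real root of $\g_K$. This is clear for $\alpha\in\Sigma$. Otherwise \eqref{dec} has at least two terms, and one of them has $c=(\alpha,\alpha_t)>0$. The root $s_\alpha\alpha_t=\alpha_t-c\alpha$ is negative. So $\alpha_t$ is real, say $\alpha_t=\beta_k$.

We claim that the balanced real root $\alpha-c\beta_k$ is positive. If not, decompose $\alpha$ and $c\beta_k-\alpha$ into elements of $\Sigma$. Pairing with $\beta_k$ and using \eqref{neg}, we see that $\beta_k$ occurs at least $c$ times in total. Then nothing else occurs, so $\alpha$ is a multiple of $\beta_k$, a contradiction. Now apply the induction hypothesis to $\alpha-c\beta_k$ and reflect.
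\end{proof}

Let $\mathfrak u$ be the part of $\mathfrak n_K$ of positive size. It is an $L$-submodule of $\bigoplus_{m>0}\g_m$, and its highest weights are balanced roots. If a type $\alpha$ is a real root, then $\dim\g_\alpha=1$. Moreover, $\alpha-\varepsilon_j$ has norm at least $4$ for $j\in J$, so $\g_\alpha$ consists of highest vectors. Therefore, in sizes at most $n$,
\begin{equation}\label{u}
\mathfrak u\simeq R\oplus(\text{a sum of simple constituents of }I).
\end{equation}

Let $\mathcal N$ be the category of modules whose composition factors are among the $S_k$. Let $B(\infty)$ be the crystal of $U(\mathfrak n_K)$, with its string functions $\epsilon_k,\epsilon_k^*$. By (M5) and \cite{KS}, its elements $b$ correspond bijectively to the irreducible components of the varieties of modules in $\mathcal N$ with given multiplicities of the $S_k$. These multiplicities are given by the weight of $b$, and a general module $N$ of the component satisfies
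\begin{equation}\label{eps}
\dim\Hom(N,S_k)=\epsilon_k(b),\qquad\dim\Hom(S_k,N)=\epsilon^*_k(b).
\end{equation}

We also use two standard properties \cite{Ka}. First, the ideals $e_kU(\mathfrak n_K)$ and $U(\mathfrak n_K)e_k$ are spanned by the canonical basis elements with $\epsilon_k>0$ and $\epsilon_k^*>0$, respectively. Second, the crystal of the simple module with dominant highest weight $(w_k)$ is $\{b\mid\epsilon_k^*(b)\leqslant w_k\text{ for all }k\}$, with the same functions $\epsilon_k$.

\begin{lemma}\label{rigid}
A type $\lambda$ is the dimension vector of a strict module in $\mathcal N$ if and only if $E_\lambda$ occurs in $\Sym(\mathfrak u)$.
\end{lemma}

\begin{proof}
Put $U=U(\mathfrak n_K)$. By Lemma \ref{strict}, \eqref{eps} and semicontinuity, such a module exists if and only if some $b$ of degree $\lambda$ has $\epsilon_j(b)=\epsilon_j^*(b)=0$ for all $j\in J$. This means that
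$$U\big/\textstyle\sum_{j\in J}(e_jU+Ue_j)$$
is nonzero in degree $\lambda$. By the Poincar\'e--Birkhoff--Witt theorem, $U/\sum_J Ue_j\simeq U(\mathfrak u)\simeq\Sym(\mathfrak u)$, and left multiplication by $e_j$ becomes the adjoint action. The $e_j$ are the lowering operators of $L$. So the dimension of the quotient in degree $\lambda$ is the multiplicity of $E_\lambda$.
\end{proof}

\sect{7}{Nonrigid modules and imaginary roots}

\begin{lemma}\label{sum}
A sum of positive imaginary roots is an imaginary root. So is $\gamma+\beta$, if $\gamma$ is a positive imaginary root, $\beta$ is a positive real root, and $(\gamma,\beta)<0$.
\end{lemma}

\begin{proof}
Every Weyl translate of a positive imaginary root is positive, and its support is connected and contains the centre. The same then holds for a sum of such roots. A translate of the sum of minimal height pairs nonpositively with every $\varepsilon_v$, which proves the first assertion. In the second, $\gamma+\beta$ lies in the $\beta$-string through $\gamma$ and has norm at most $(\gamma,\gamma)$.
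\end{proof}

\begin{lemma}\label{socle}
If the socle of $X$ is simple and not rigid, then $\gamma=\dim X$ is an imaginary root.
\end{lemma}

\begin{proof}
We use induction on the height of $\gamma$, allowing arbitrary parameters. The support of $\gamma$ is connected, since $X$ is indecomposable. So we may assume that $c=(\gamma,\varepsilon_v)>0$ for some $v$. If $\varepsilon_v$ is not balanced, apply (M3). Otherwise $\Hom(S_v,X)=0$, and (M2) gives a surjection $X\to S_v^{\oplus c}$. Its kernel has the same socle as $X$ and has dimension vector $s_v\gamma$.
\end{proof}

Call a module \emph{clean} if no $S_k$, $k\in K$, is a submodule or a quotient of it. If $S$ is clean, there are no nonzero maps between $S$ and objects of $\mathcal N$ in either direction. By (M2),
$$w_k(S):=-(\dim S,\beta_k)=\dim\Ext^1(S_k,S)=\dim\Ext^1(S,S_k).$$

\begin{lemma}\label{ext}
Let $S$ be clean, and let $N\in\mathcal N$ satisfy $\dim\Hom(S_k,N)\leqslant w_k(S)$ for all $k$. Then there is an exact sequence $0\to S\to X\to N\to0$ with $\Hom(S_k,X)=0$ and $\Hom(X,S_k)=\Hom(N,S_k)$ for all $k$.
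\end{lemma}

\begin{proof}
Let $N'$ be the socle of $N$. Choose a class in $\Ext^1(N',S)$ that induces injections $\Hom(S_k,N')\to\Ext^1(S_k,S)$ for all $k$. It lifts to $\Ext^1(N,S)$, because $\Ext^2(N/N',S)\simeq\Hom(S,N/N')^*=0$. The long exact sequences give both assertions.
\end{proof}

Call a vector \emph{good} if, for every finite set $Z$ of nonrigid simple modules, it is the dimension vector of a clean module with no composition factor in $Z$. Sums of good vectors are good. Imaginary roots in $\Sigma$ are good by (M4). A good vector pairs nonpositively with every $\beta_k$.

\begin{lemma}\label{path}
Let $\gamma,\gamma'$ be good imaginary roots. Let $k_1,\ldots,k_l$ be a path in $K$ with distinct vertices, such that $(\gamma,\beta_{k_1})<0$ and $(\gamma',\beta_{k_l})<0$. Put $\pi=\sum_t\beta_{k_t}$. Then $\gamma+\pi+\gamma'$ is a good imaginary root, and
$$p(\gamma+\pi+\gamma')\geqslant p(\gamma)+p(\gamma').$$
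\end{lemma}

\begin{proof}
Adding $\beta_{k_1},\ldots,\beta_{k_l},\gamma'$ to $\gamma$ in turn gives imaginary roots by Lemma \ref{sum}. The inequality follows from $(\pi,\pi)\leqslant2$, $(\gamma,\pi)\leqslant-1$, $(\gamma',\pi)\leqslant-1$ and $(\gamma,\gamma')\leqslant0$.

Choose clean modules $S,S'$ of dimensions $\gamma,\gamma'$ that avoid $Z$ and have no common nonrigid composition factor. Then $\Hom(S,S')=0$. By (M5), $\mathcal N$ contains a uniserial module $N$ along the path, with socle $S_{k_1}$ and top $S_{k_l}$. Let $X$ be given by Lemma \ref{ext}, and let $Y$ be the kernel of $X\to S_{k_l}$.

We have $\Hom(Y,S')=0$, so $\Ext^2(S',Y)=0$. Hence a nonzero class in $\Ext^1(S',S_{k_l})$ lifts to $\Ext^1(S',X)$. The resulting extension has no submodule $S_k$, because neither $X$ nor $S'$ has one. It has no quotient $S_k$, because $S'$ has none and the map $X\to S_{k_l}$ does not extend. So it is clean.
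\end{proof}

Let $F$ be the set of balanced positive imaginary roots $\beta$ of size at most $n$ with $(\beta,\beta_k)\leqslant0$ for all $k\in K$.

\begin{lemma}\label{good}
Every $\beta\in F$ is good.
\end{lemma}

\begin{proof}
We use induction on height. By \eqref{dec} there is an expression
$$\beta=\gamma_1+\cdots+\gamma_m+\sum_{k\in K}c_k\beta_k,\qquad \sum p(\gamma_t)\geqslant p(\beta),$$
with good imaginary roots $\gamma_t$ and integers $c_k\geqslant0$. Here $m\geqslant1$, since $p(\beta)>0$. Choose such an expression with $m$ minimal.

Consider the connected components of the subgraph $\{k\mid c_k>0\}$. Say that a component is attached to $\gamma_t$ if $(\gamma_t,\beta_k)<0$ for one of its vertices $k$. By Lemma \ref{path} and minimality, no component is attached to two of the $\gamma_t$. So $\beta$ is a sum of blocks of two kinds. A block of the first kind is the sum of the $c_k\beta_k$ over one unattached component. A block of the second kind is $\gamma_t+\nu_t$, where $\nu_t$ is the sum over all components attached to $\gamma_t$.

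Every block $\theta$ has $(\theta,\beta_k)\leqslant0$ for all $k$. Indeed, if $k$ belongs to one of its components, then $(\theta,\beta_k)=(\beta,\beta_k)$. Otherwise every summand of $\theta$ pairs nonpositively with $\beta_k$.

A block of the first kind is therefore the degree of an imaginary root of $\g_K$. By Lemma \ref{emb} it is an imaginary root of $\g$.

For a block $\theta$ of the second kind, start from $\gamma_t$ and add the summands $\beta_k$ of $\nu_t$ one at a time, as long as some remaining one pairs negatively with the current sum. By Lemma \ref{sum} we obtain $\theta=\gamma+\rho$, where $\gamma$ is an imaginary root and $(\gamma,\beta_k)\geqslant0$ for all summands $\beta_k$ of the remainder $\rho$. For these $k$ we have $(\rho,\beta_k)\leqslant0$. As before, the connected components of $\rho$ are imaginary roots, and so is $\theta$ by Lemma \ref{sum}.

Thus all blocks lie in $F$. If there are two or more, induction applies. Otherwise $\beta=\gamma_1+\nu_1$, and
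$$0\leqslant(\beta,\beta)-(\gamma_1,\gamma_1)=(\beta,\nu_1)+(\gamma_1,\nu_1).$$
The right-hand side is negative unless $\nu_1=0$. Hence $\beta=\gamma_1$ is good.
\end{proof}

\begin{lemma}\label{imag}
Let a type $\gamma$ be a balanced imaginary root, and let $Z$ be a finite set of nonrigid simple modules. Then there is a strict module of dimension $\gamma$ with no rigid simple submodule and no composition factor in $Z$.
\end{lemma}

\begin{proof}
Apply reflections in the $\beta_k$ to $\gamma$ as long as they lower the height. We reach some $\beta\in F$. By Lemma \ref{good}, there is a clean module $S$ of dimension $\beta$ that avoids $Z$.

Consider the crystal of highest weight $(w_k(S))$. Applying the same reflections in reverse order to its highest element gives an extremal element $b$ of degree $\gamma-\beta$. Its weight has the coordinates $-(\gamma,\beta_k)$. Therefore
$$\epsilon_k^*(b)\leqslant w_k(S),\qquad\epsilon_k(b)=\max\{0,(\gamma,\beta_k)\}.$$
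In particular, $\epsilon_j(b)=0$ for $j\in J$. Take $N$ as in \eqref{eps} and $X$ as in Lemma \ref{ext}. The module $X$ is strict by Lemma \ref{strict} and has the other required properties.
\end{proof}

\sect{8}{Proof of Theorem \ref{t1}}

By \eqref{u}, the modules $\Sym(R)\otimes{\rm T}(I)$ and $\Sym(\mathfrak u)\otimes{\rm T}(I)$ have the same simple constituents of size at most $n$. We work with the latter.

Let $\lambda$ be solvable, and let $X$ be a strict module of dimension $\lambda$. Let $N$ be its largest submodule in $\mathcal N$. Then $X/N$ has no rigid simple submodule. If $X/N\neq0$, choose a simple submodule $S$ of it, and let $X_1\subseteq X/N$ be the largest submodule containing $S$ with $X_1/S\in\mathcal N$. The socle of $X_1$ is $S$, and $(X/N)/X_1$ again has no rigid simple submodule. Continuing, we obtain a filtration of $X$ with factors $N,X_1,\ldots,X_m$, where every $X_t$ has a simple nonrigid socle.

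By Lemmas \ref{strict} and \ref{rigid}, the type of the solution given by $N$ occurs in $\Sym(\mathfrak u)$. By Lemma \ref{strict}, the type of the solution given by $X_t$ is the dimension vector of a nonzero submodule of $X_t$. By Lemma \ref{socle} it is a balanced imaginary root. Lemma \ref{glue}(i) now shows that $E_\lambda$ occurs in $\Sym(\mathfrak u)\otimes I^{\otimes m}$.

Conversely, let $E_\lambda$ occur in $\Sym(\mathfrak u)\otimes I^{\otimes m}$. If $m=0$, then $\lambda$ is solvable by Lemma \ref{rigid}. Otherwise $E_\lambda$ occurs in $E_\mu\otimes E_\gamma$, where $\gamma$ is a balanced imaginary root and $\mu$ is solvable by induction on $m$.

Let $Y$ be a strict module of dimension $\mu$. Apply Lemma \ref{imag} to $\gamma$ and the set of nonrigid composition factors of $Y$, and call the resulting module $X$. No simple submodule of $X$ is a composition factor of $Y$. Hence $\Hom(Y,X)=0$, and $\lambda$ is solvable by (M1) and Lemma \ref{glue}(ii). \qed

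\sect{9}{Proof of Theorem \ref{t2}}

Let $\Xi_i$ be the set of eigenvalues of $C_i$. For a type $\lambda$, let $m_\lambda$ be the multiplicity of the trivial character in the corresponding product of $d$ irreducible characters. For a vector $\alpha$ of size at most $n$ with all $a_{ij}\geqslant0$, let $c_\alpha$ be its multiplicity in the product of the $d$ characters parabolically induced from $\bigotimes_j(\xi_{ij}\circ\det_{a_{ij}})$. These induced characters decompose with the Kostka numbers $K_{\lambda\alpha}$ as multiplicities \cite[Ch.\,IV]{M}. Hence
$$\sum_\alpha c_\alpha x^\alpha=\sum_\lambda m_\lambda\operatorname{ch}E_\lambda,\qquad x^\alpha:=\prod x_{ij}^{a_{ij}} .$$
Here and below, terms of size greater than $n$ are discarded.

By Mackey's formula, $c_\alpha$ is the number of orbits on the multiple flag variety over $\mathbb F_q$ on whose stabilizers the product of the inducing characters is trivial. Decompose a system of flags into indecomposables. Its stabilizer is the extension, by a unipotent group, of a product of groups $\GL_m(\mathbb F_{q^r})$. There is one such group for each indecomposable summand of multiplicity $m$ whose endomorphism ring has residue field $\mathbb F_{q^r}$. If this summand has dimension vector $\beta$, with parts $b_{ij}$, the character on that group is $\prod\xi_{ij}^{b_{ij}/r}$ composed with the norm of the determinant. It is trivial exactly when $\beta/r$ is balanced.

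Let $N_\beta$ be the number of indecomposables of dimension $\beta$ with this property. Then
$$\sum c_\alpha x^\alpha=\prod_\beta(1-x^\beta)^{-N_\beta}.$$
In particular, $\sum N_\beta x^\beta$ is invariant under the Weyl group of $L$. Write it as $\sum_\alpha W_\alpha\operatorname{ch}E_\alpha$, summing over balanced types. With $>$ denoting the dominance order,
\begin{equation}\label{W}
W_\alpha=N_\alpha-\sum_{\alpha'>\alpha}K_{\alpha'\alpha}W_{\alpha'}.
\end{equation}

By \cite{K1}, the number $A_\alpha(q)$ of absolutely indecomposable systems is a monic polynomial of degree $p(\alpha)$ if $\alpha$ is a root, and is zero otherwise. Counting Galois orbits, with $\mu$ the M\"obius function, gives
$$N_\alpha=\sum_{r:\ \alpha/r\text{ balanced}}\ \frac1r\sum_{s|r}\mu(r/s)A_{\alpha/r}(q^s).$$
So $N_\alpha=0$ unless $\alpha$ is a balanced root. For balanced roots there are three cases.
\begin{itemize}
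\item If $p(\alpha)=0$, then $N_\alpha=1$.
\item If $p(\alpha)=1$, the leading term of $N_\alpha$ is $q^r/r$, where $r$ is the largest integer such that $\alpha/r$ is a balanced root.
\item If $p(\alpha)\geqslant2$, the leading term is $q^{p(\alpha)}$, since $rp(\alpha/r)<p(\alpha)$ for $r>1$.
\end{itemize}

If $\alpha'>\alpha$, then $p(\alpha')<p(\alpha)$. If moreover $\alpha'$ is a root, so is $\alpha$, because both are then weights of the same $L$-module $\g_m$. Thus \eqref{W} gives $W_\alpha=0$ for nonroots and $W_\alpha=1$ for balanced real roots. For $p(\alpha)=1$ it shows that $W_\alpha$ and $N_\alpha$ have the same leading term.

For a balanced root with $p(\alpha)\geqslant2$, we claim that $W_\alpha$ has degree $p(\alpha)$ and positive leading coefficient. By induction, only the terms of \eqref{W} with $p(\alpha')=1$ need attention. Let $W_{\alpha'}$ have leading term $q^r/r$ with $r\geqslant2$. Then all parts of $\alpha'$ are divisible by $r$. The type $\alpha$ is reached from $\alpha'$ by moving boxes down one at a time. The first move raises $p$ by at least $r-1$, and each further move raises it by at least $1$. Hence $p(\alpha)\geqslant r$.

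If equality holds, a single box was moved between two rows differing by $r$. These rows are adjacent, so $K_{\alpha'\alpha}=1$. They are also the only rows of $\alpha$ whose lengths are not divisible by $p(\alpha)$, so $\alpha$ determines $\alpha'$. The leading coefficient of $W_\alpha$ is therefore $1$ or $1-1/r$, which proves the claim.

For fixed $n,d$ only finitely many polynomials $W_\alpha$ arise. So for $q\geqslant q_0(n,d)$ we have $W_\alpha\geqslant n$ for all balanced imaginary roots. Then $m_\lambda$ is the multiplicity of $E_\lambda$ in $\Sym(\bigoplus E_\alpha^{\oplus W_\alpha})$. In sizes at most $n$, this module has the same constituents as $\Sym(R)\otimes{\rm T}(I)$, and Theorem \ref{t1} applies.

For unipotent characters, $m_\lambda$ is a polynomial in $q$ with nonnegative coefficients \cite{L2}. So its vanishing does not depend on $q$. \qed

\sect{10}{Proof of Theorem \ref{t3}}

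Unipotent characters are real, and unipotent classes are stable under inversion. Hence (ii) and (iii) are equivalent by Theorem \ref{t2}. If a product of two elements of $C$ is regular unipotent, then comparing ranks gives $n-1\leqslant2(n-\mu_1)$. So (ii) implies (i).

Assume (i), and let $\tau$ be a partition of $n$. We show that the type $(\mu,\mu,\tau)$ is solvable. Let $V_1,V_2,V_3$ be the standard modules of the three factors of $L$, and write $\mathbb S$ for Schur functors. Let $m$ be the number of columns of $\tau$ of odd length, and put $k=(n-m)/2$. By Example \ref{e2}, $\Sym(R)$ contains
\begin{equation}\label{two}
\Sym^k(\wedge^2V_1\otimes\wedge^2V_2\otimes\wedge^2V_3)\otimes\Sym^m(V_1\otimes V_2\otimes V_3).
\end{equation}

Remove the last box from each odd column of $\tau$, and call the result $\beta$. Then $\mathbb S_\beta V_3$ occurs in $\Sym^k(\wedge^2V_3)$. By Pieri's rule, $\mathbb S_\tau V_3$ occurs in $\mathbb S_\beta V_3\otimes\Sym^mV_3$.

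Since $n-\mu_1\geqslant\lfloor n/2\rfloor\geqslant k$, we have $\sum_j\min\{\mu_j,k\}\geqslant2k$. So $\mu$ contains a partition $\alpha$ of $2k$ with $\alpha_1\leqslant k$. The functor $\mathbb S_\alpha$ occurs in $(\wedge^2)^{\otimes k}$, and hence in $\mathbb S_\pi\circ\wedge^2$ for some partition $\pi$ of $k$. By the Cauchy formula, the first factor of \eqref{two} contains $E_{(\alpha,\alpha,\beta)}$.

Choose a partition $\rho$ of $m$ such that $\mathbb S_\mu$ occurs in $\mathbb S_\alpha\otimes\mathbb S_\rho$. The second factor of \eqref{two} contains $E_{(\rho,\rho,(m))}$. Thus $E_{(\mu,\mu,\tau)}$ occurs in \eqref{two}, and Theorem \ref{t1} gives (ii). \qed

\end{document}
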